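\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{corollaryA}[theoremA]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\Syl}{\mathrm{Syl}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\step}[2]{\medskip\noindent(#1) \textit{#2}\par\smallskip}

\title[Simple groups and their $2$-fusion systems]{A characterization of the known finite simple groups by their $2$-fusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

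\begin{document}

\begin{abstract}
We prove that a finite simple group is a known simple group as soon as its $2$-fusion system has a known component, and we determine all coincidences between the $2$-fusion systems of the known simple groups. The proofs use neither the classification of finite simple groups nor any assumption on the composition factors of local subgroups. This removes the inductive hypothesis from Kaspczyk's characterization of $PSL_n(q)$ and $PSU_n(q)$, $q$ odd, and extends it to every known simple group. As a consequence, the conjectured classification of simple saturated $2$-fusion systems implies the classification of finite simple groups.
\end{abstract}

\maketitle

\section{Introduction}
Aschbacher has proposed to rebuild the proof of the classification of finite simple groups (CFSG) around saturated fusion systems (see \cite{A19} and \cite[Part II]{AKO}). The first step of his programme is to classify the simple saturated fusion systems on nonabelian $2$-groups. Each of them is expected to be \textit{known}, that is, to be either the $2$-fusion system of a known simple group or one of the Benson--Solomon systems constructed in \cite{LO}. The second step is to recover the simple groups from their fusion systems. This paper is concerned with the second step.

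Kaspczyk \cite{K} determined the simple groups $G$ having the $2$-fusion system of $PSL_n(q)$, $q$ odd. For $n\ge6$, he assumes the following.
\begin{equation}\tag{$\mathcal{CK}$}\label{CK}
\text{For each involution $x\in G$, all components of $C_G(x)/O(C_G(x))$ are known.}
\end{equation}
We drop this assumption, and we replace $PSL_n(q)$ by an arbitrary known simple group.

As in \cite{K}, we write $a\sim b$ for odd integers $a,b\neq\pm1$ if $(a-1)_2=(b-1)_2$ and $(a+1)_2=(b+1)_2$. Let $\approx$ be the equivalence relation on the known simple groups generated by isomorphism and the following relations, in which $q,q^*$ are odd prime powers and $\varepsilon,\varepsilon^*\in\{+,-\}$.
\begin{enumerate}
\item[(i)] $X^\varepsilon(q)\approx X^{\varepsilon^*}(q^*)$ if $\varepsilon q\sim\varepsilon^*q^*$ and $X$ is $PSL_n$ ($n\ge3$), $P\Omega_{4n+2}$ ($n\ge2$) or $E_6$.
\item[(ii)] $X(q)\approx X(q^*)$ if $(q^2-1)_2=(q^{*2}-1)_2$ and $X$ is $PSL_2$, $PSp_{2n}$, $\Omega_{2n+1}$, $P\Omega^+_{4n}$, $P\Omega^-_{4n}$ ($n\ge2$), $G_2$, $F_4$, $E_7$ or $E_8$.
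\item[(iii)] $G_2(q)\approx{}^3D_4(q)$, \ ${}^2G_2(q)\approx J_1$ ($q\geq 27$), \ $PSL_3(3)\approx M_{11}$, \ $A_{2n}\approx A_{2n+1}$ ($n\ge3$).
\end{enumerate}

\begin{theoremA}\label{A}
Let $G$ be a finite simple group, and let $H$ be a known finite simple group. Then the $2$-fusion systems of $G$ and $H$ are isomorphic if and only if $G$ is known and $G\approx H$.
\end{theoremA}

It is not clear a priori that the $2$-fusion system of a simple group is close to being simple. Our second result therefore asks for only one known component. A component $\mathcal C$ of a fusion system is called \textit{known} if $\mathcal C/Z(\mathcal C)$ is known.

\begin{theoremA}\label{B}
Let $G$ be a finite group, and let $\mathcal C$ be a known component of the $2$-fusion system of $G$. Then $\mathcal C$ is the $2$-fusion system of a known component of $G/O(G)$. In particular, if $G$ is simple, then $G$ is known and $\mathcal C$ is its whole $2$-fusion system.
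\end{theoremA}

\begin{corollaryA}\label{C}
If every simple saturated fusion system on a nonabelian $2$-group is known, then every finite simple group is known.
\end{corollaryA}

Theorems \ref{A} and \ref{B} contain the three main results of \cite{K}, without (\ref{CK}). As in \cite{K}, it is essential that the CFSG is not used. We do use substantial theorems which precede it and carry no hypothesis on unknown simple groups. Besides the odd order theorem, the main ones are stated in Section \ref{prelim}. They include Aschbacher's classical involution theorem, which \cite{K} does not use. For the sporadic groups and a few other small groups, we rely on the recognition theorems stated in Section \ref{spor}.

The sufficiency part of Theorem \ref{A} is essentially due to Broto, M\o ller and Oliver \cite{BMO}. Several of our arguments have predecessors. The classical involution theorem is used to recognize $\Omega_7(q)$ from its fusion system in an argument of Solomon given in \cite[Proposition 3.4]{LO}. The signalizer functor of Section \ref{red} is modelled on Goldschmidt's treatment of product fusion \cite{G75}. In characteristic $2$, the passage from a parabolic amalgam to the whole group by Holt's theorem is familiar from \cite{PPSS}. Groups with the local structure of an alternating group were studied in \cite{So78} and \cite{A08}.

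Section \ref{prelim} contains preliminaries. In Section \ref{red}, we show that a minimal simple counterexample to Theorem \ref{B} satisfies (\ref{CK}) and has the fusion system of a known almost simple group. Groups with these two properties are identified in Sections \ref{setup}--\ref{spor}. The main results are deduced in Section \ref{main}.

\medskip
\textit{Notation and Terminology.} Groups are finite, except for one free amalgamated product, and simple groups are nonabelian. We follow \cite{AKO}, \cite{GLS3} and \cite{KS}. A quasisimple group is \textit{known} if its simple quotient is known. A group $X$ is \textit{core-free} if $O(X)=1$. We identify $2$-subgroups with their images modulo normal subgroups of odd order. The $2$-fusion system of $X$ is denoted by $\F(X)$. If $R\in\Syl_2(X)$ has been fixed and $L$ is subnormal in $X$, then $\F(L)$ means $\F_{R\cap L}(L)$. For an involution $x$ of the group named $G$, we set $\Cb(x):=C_G(x)/O(C_G(x))$.

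\section{Preliminaries on finite groups and fusion systems}\label{prelim}

\subsection{Quoted results}
The \textit{Bender groups} are the simple groups $PSL_2(2^m)$, $Sz(2^m)$ and $PSU_3(2^m)$. The \textit{Goldschmidt groups} are the Bender groups, the simple groups $PSL_2(q)$ with $q\equiv\pm3\bmod8$, the simple groups ${}^2G_2(q)$, and $J_1$. We also apply this term to their perfect central extensions.

\begin{theorem}\label{groups}
Let $G$ be a simple group and $S\in\Syl_2(G)$.
\begin{enumerate}
\item[(i)] \textup{(\cite{G74}, \cite{Bo})} If $O_2(\F_S(G))\ne1$, then $G$ is a Goldschmidt group.
\item[(ii)] \textup{(\cite{G75})} Any two nontrivial strongly closed subgroups of $S$ intersect nontrivially.
\item[(iii)] \textup{(\cite{Be})} If $G$ has a strongly embedded subgroup, then $G$ is a Bender group.
\item[(iv)] \textup{(\cite{A74})} If $m(S)\ge3$ and $G\ne\langle N_G(P)\mid P\le S,\ m(P)\ge2\rangle$, then $G$ is a Bender group or $J_1$.
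\end{enumerate}
Now let $M<G$, and let $z\in M$ be an involution with $C_G(z)\le M$ and $z^G\cap M=z^M$.
\begin{enumerate}
\item[(v)] \textup{(\cite{A74}, \cite[Theorem ZD]{GLS4})} If $C_G(uz)\le M$ whenever $z\ne u\in z^G\cap C_G(z)$, then $G$ is a Bender group.
\item[(vi)] \textup{(\cite{Ho})} If $z\in Z(S)$, then $G$ is a Bender group, or $G\cong A_n$ and $M\cong A_{n-1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem I and Corollary III]{A77}}]\label{cit}
Let $X$ be a group with $F^*(X)$ simple. Let $z\in X$ be an involution and $C:=C_X(z)$.
\begin{enumerate}
\item[(i)] Suppose that $z$ lies in a subnormal subgroup of $C/O(C)$ which is $SL_2(3)$ or is quasisimple of $2$-rank $1$. Then $F^*(X)$ is of Lie type in odd characteristic or is $M_{11}$.
\item[(ii)] Let $K$ be a subnormal subgroup of $C$ with nonabelian Sylow $2$-subgroups whose only involution is $z$. Suppose that $k^X\cap C\subseteq N_X(K)$ for all $2$-elements $k\in K\setminus\langle z\rangle$, and that $[K,K^g]\le O(C)$ for all $g\in C\setminus N_X(K)$. Then $F^*(X)$ is as in (i), or is $M_{12}$, $Sp_6(2)$ or $\Omega_8^+(2)$.
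\end{enumerate}
\end{theorem}

\begin{theorem}\label{fus}
The following hold.
\begin{enumerate}
\item[(i)] \textup{(\cite[Theorem 5.6.18]{A21}, \cite{OR})} Let $H$ be a known simple group and $S\in\Syl_2(H)$. If $H$ is a Goldschmidt group, then $S\trianglelefteq\F_S(H)$. Otherwise $\F_S(H)$ is simple.
\item[(ii)] \textup{(\cite[Section 5]{BMOR})} If $\F$ is saturated and $F^*(\F)$ is the $2$-fusion system of a known simple group, then $\F$ is realized by a core-free group with known components.
\item[(iii)] \textup{(\cite{HL}; \cite{So74}, \cite[Proposition 3.4]{LO})} If $\F$ is saturated and $F^*(\F)$ is a Benson--Solomon system, then $O^2(\F)=F^*(\F)$. No group realizes a Benson--Solomon system.
\end{enumerate}
Now let $X$ and $X^*$ be groups with the same fusion system on a common Sylow $2$-subgroup $S$.
\begin{enumerate}
\item[(iv)] \textup{(\cite[Theorem III.5.10]{AKO})} If $F^*(X)$ and $F^*(X^*)$ are $2$-groups, then some isomorphism $X\to X^*$ is the identity on $S$.
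\item[(v)] \textup{(\cite{Ch}, \cite{GL})} If $C_X(P)=Z(P)=C_{X^*}(P)$ for all centric $P\le S$, then there are isomorphisms $\rho_P:N_X(P)\to N_{X^*}(P)$, for $P$ centric, such that $\rho_P$ is the identity on $N_S(P)$ and agrees with $\rho_{P'}$ on $N_X(P)\cap N_X(P')$ whenever $P\le P'$.
\end{enumerate}
\end{theorem}

Part (v) is the uniqueness of centric linking systems, in the case where both linking systems are transporter categories. The cited versions of these results are independent of the CFSG.

We also use two standard tools. The first is \textit{$L$-balance} \cite[Theorem 3.1]{GW75}: if $P$ is a $2$-subgroup of $X$, then each $2$-component of $C_X(P)$ lies in the product of the $2$-components of $X$. The second is the \textit{signalizer functor theorem} \cite[11.3.2]{KS}. Let $A\le X$ be an elementary abelian $2$-group of rank at least $3$. For $a\in A^\#$, let $\theta(a)$ be an $A$-invariant subgroup of $C_X(a)$ of odd order, and assume that $\theta(a)\cap C_X(b)\le\theta(b)$ for all $a,b\in A^\#$. Then $W:=\langle\theta(a)\mid a\in A^\#\rangle$ has odd order and $C_W(a)=\theta(a)$. In particular, $W=\langle\theta(u)\mid u\in U^\#\rangle$ for each four-group $U\le A$.

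Properties of the known groups are taken from \cite{GLS3} and \cite{Atlas}. In particular, almost simple groups with known socle satisfy (\ref{CK}).

\subsection{Components}

\begin{lemma}\label{Z}
Let $L$ be a component of a core-free group $X$, let $U\in\Syl_2(L)$, and let $x\in C_X(U)$ be a $2$-element. If each morphism of $\F_U(L)$ is induced by an element of $C_X(x)$, then $[L,x]=1$.
\end{lemma}

\begin{proof}
An element which conjugates a subgroup of $U$ not contained in $Z(L)$ into $U$ normalizes $L$. So we may work in $N_X(L)$. The claim is then a case of the main result of \cite{HS}: if $N$ is a core-free normal subgroup of a group with Sylow $2$-subgroup $R$, then $C_R(\F(N))=C_R(N)$. For the prime $2$, this rests only on Glauberman's $Z^*$-theorem.
\end{proof}

\begin{lemma}\label{comp}
Let $X$ be core-free, $R\in\Syl_2(X)$ and $\D:=\F_R(X)$.
\begin{enumerate}
\item[(i)] The components of $\D$ are the components of the systems $\F(L)$, where $L$ runs through the components of $X$.
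\item[(ii)] For such $L$, the system $\F(L)$ has no component if and only if $L$ is a Goldschmidt group. If $L$ is known and not a Goldschmidt group, then $\F(L)$ is quasisimple with center $Z(L)$.
\item[(iii)] Let $X^*$ be core-free with $R\in\Syl_2(X^*)$ and $\F_R(X^*)=\D$. Suppose that all components of $X$ and $X^*$ are known. Then there is a bijection $L\mapsto L^*$ between their non-Goldschmidt components such that $\F(L)=\F(L^*)$, $Z(L)=Z(L^*)$ and $\F(L/Z(L))\cong\F(L^*/Z(L^*))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\mathcal N\trianglelefteq\D$, then each component of $\D$ is a component of $\mathcal N$ or has its Sylow group in $C_R(\mathcal N)$ (see \cite[Chapter 9]{A11} and \cite[Section 7]{CH}). By \cite{HS}, $C_R(\F(F^*(X)))=Z(F^*(X))$ is abelian. So we may assume that $X=F^*(X)$ in (i). If a component of $\D$ were a component of no $\F(L)$, then for the same reason its Sylow group would centralize $O_2(X)$ and every $L$, which is absurd. This proves (i).

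If $\F(L)$ has no component, then it is constrained. Hence $O_2(\F(L))>Z(L)$, and Theorem \ref{groups} (i) applies to $L/Z(L)$. The rest of (ii) follows from Theorem \ref{fus} (i), and (iii) follows from (i) and (ii).
\end{proof}

Let $L$ be a core-free quasisimple Goldschmidt group and $T\in\Syl_2(L)$. We recall some facts.
\begin{itemize}
\item $L$ is simple, or $SL_2(r)$ with $r\equiv\pm3\bmod 8$, or a proper cover of $Sz(8)$.
\item A complement $\Lambda$ to $T$ in $N_L(T)$ satisfies $[T,\Lambda]=T$ and $C_T(\Lambda)=Z(L)$.
\item The order of $N_L(T)/TC_L(T)$ is divisible by $2^m-1$ for some $m\ge2$. It is a power of $3$ only if $L/Z(L)\cong PSL_2(r)$ with $r$ odd, and then it is $3$.
\item Each non-inner $2$-element of $\Aut(L)$ normalizing $T$ acts nontrivially on $N_L(T)/TC_L(T)$.
\end{itemize}

\begin{lemma}\label{O2}
Let $X$ be core-free with known components, $R\in\Syl_2(X)$, $\D:=\F_R(X)$ and $P:=O_2(\D)$. Let $L_1,\dots,L_m$ be the Goldschmidt components of $X$, and set $T_j:=R\cap L_j$. Then $P$ is the central product $O_2(X)T_1\cdots T_m$. Moreover, if $\Lambda_j\le\Aut(P)$ is induced by a complement to $T_j$ in $N_{L_j}(T_j)$, then $\Lambda_j\Inn(P)$ is subnormal in $\Aut_\D(P)$, $[P,\Lambda_j]=T_j$ and $C_P(\Lambda_j)=C_P(L_j)$.
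\end{lemma}

\begin{proof}
We have $P_0:=O_2(X)T_1\cdots T_m=O_2(\F(F^*(X)))\le P$. As $P$ centralizes the components of $\D$, it centralizes the non-Goldschmidt components of $X$ by Lemma \ref{Z}. Since $\Aut_P(P_0)$ is a normal $2$-subgroup of $\Aut_X(P_0)$, the group $P$ centralizes $\prod_jN_{L_j}(T_j)/T_jC_{L_j}(T_j)$. So $P$ normalizes each $L_j$ and induces inner automorphisms on it. Hence $P=P_0(P\cap C)$, where $C:=C_X(E(X))$. Now $F^*(C)=O_2(X)$, and $P\cap C$ induces a normal $2$-subgroup of $\Aut_C(O_2(X))\cong C/Z(O_2(X))$. Thus $P\cap C\le O_2(X)$ and $P=P_0$. The last statement follows since $N_{L_j}(T_j)$ is subnormal in $N_X(P)$.
\end{proof}

\subsection{Cores}
A quasisimple group $L$ is \textit{locally balanced} if $O(C_X(x))=1$ whenever $\Inn(L)\le X\le\Aut(L)$ and $x\in X$ is an involution. A Goldschmidt group has this property unless its simple quotient is $PSL_2(r)$ with $r$ odd.

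\begin{lemma}\label{balance}
Let $G$ be a simple group which is not a Goldschmidt group. Suppose that $S\in\Syl_2(G)$ has a normal elementary abelian subgroup of order $8$, and that all components of all the groups $\Cb(x)$ are locally balanced. Then $O(C_G(x))=1$ for every involution $x$ of $G$.
\end{lemma}

\begin{proof}
This is the standard argument of Gorenstein and Walter. By \cite[Corollary 5.6]{GW75}, $O(C_G(a))\cap C_G(b)\le O(C_G(b))$ for commuting involutions $a,b$. By \cite[Lemma 8.4]{GW75}, any two four-groups in $S$ are joined by a chain of four-groups in which consecutive members commute. So $W:=\langle O(C_G(u))\mid u\in U^\#\rangle$ has odd order and does not depend on the four-group $U\le S$. By Theorem \ref{groups} (iv), $W\trianglelefteq G$. Hence $W=1$.
\end{proof}

Statements of the following kind go back to Goldschmidt. We include a proof.

\begin{lemma}\label{coprime}
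Let a four-group $B$ act on a group $X$ of odd order, and set $X_b:=[C_X(b),B]$ for $b\in B^\#$. Then $C_{[X,B]}(B)$ equals $Y:=\langle C_{X_b}(B)\mid b\in B^\#\rangle$.
\end{lemma}

\begin{proof}
Let $X$ be a minimal counterexample, so that $X=[X,B]$. The groups $C_X(b)=X_bC_X(B)$ generate $X$, and $C_X(B)$ normalizes each $X_b$. Hence the $X_b$ generate $X$.

Let $F\le X$ be a normal subgroup of $XB$ of class at most $2$. It is an $XB$-module under $x+y:=xy[y,x]^{1/2}$. We have $F=C_F(B)\oplus\bigoplus_bF_b$, where $F_b$ is centralized by $b$ and inverted by $B\setminus\langle b\rangle$. Set $F_1:=(F\cap Y)\oplus\bigoplus_bF_b$. The group $X_b$ commutes with $b$ and so leaves $\bigoplus_{c\ne b}F_c$ invariant. It acts trivially on $C_F(b)/(F\cap X_b)$, and $F\cap X_b\subseteq F_1$. Thus $X$ acts trivially on the module $F/F_1$. In particular $F'\subseteq F_1$, so $F_1$ is a normal subgroup of $XB$ containing $[F,X]$.

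Since $C_{F_1}(B)\le Y$, the minimality of $X$ forces $F_1=1$. So every such $F$ is central in $XB$. As $X$ is solvable, it follows that $X$ is abelian, and then that $X=[X,B]=1$. This is a contradiction.
\end{proof}

\section{Reduction to the almost simple case}\label{red}
In this section, $G$ is a group of least order among the simple groups which are not known and whose $2$-fusion system has a known component. We will prove the following.

\begin{proposition}\label{reduction}
$G$ satisfies (\ref{CK}), and $\F(G)\cong\F(Y)$ for an almost simple group $Y$ whose socle is known and is not a Goldschmidt group.
\end{proposition}

Let $S\in\Syl_2(G)$ and $\F:=\F_S(G)$. By Theorem \ref{groups} (i), $O_2(\F)=1$. So $F^*(\F)=\E_1\times\dots\times\E_k$ with simple systems $\E_i$ on groups $T_i$, and $m(T_i)\ge2$. The group $T:=T_1\times\dots\times T_k$ is strongly closed, and $N_G(T)$ permutes the $\E_i$. The Frattini condition for $F^*(\F)\trianglelefteq\F$ reads as follows.
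\begin{equation}\tag{$*$}\label{frat}
\parbox{0.85\textwidth}{Each morphism of $\F$ between subgroups of $T$ is the restriction of a product of morphisms of the $\E_i$, followed by conjugation by an element of $N_G(T)$.}
\end{equation}
Hence the product of the $T_i$ over an orbit of $N_G(T)$ is strongly closed. By Theorem \ref{groups} (ii), there is only one orbit, so all the $\E_i$ are known. The fusion system $\F/T$ of $N_G(T)/T$ is an image of $\F=O^2(\F)$. So $N_G(T)/T$ has no subgroup of index $2$, and $k\ne2$.

Until the end of the proof of Lemma \ref{one}, we assume that $k\ge3$. Set $T^i:=\prod_{j\ne i}T_j$. For $1\ne P\le T$, let $I(P):=\{i\mid P\le T^i\}$.

\begin{lemma}\label{LiP}
Let $1\ne P\le T$ and $i\in I(P)$. Then $C_G(P)$ has a unique $2$-component $L_i(P)$ with Sylow $2$-subgroup $T_i$. Its fusion system is $\E_i$, and the following hold.
\begin{enumerate}
\item[(i)] $N_G(P)$ permutes the groups $L_j(P)$, $j\in I(P)$.
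\item[(ii)] $N_{T^i}(P)$ centralizes $L_i(P)/O(L_i(P))$.
\item[(iii)] If $P\le P'\le T^i$, then $L_i(P)=O(L_i(P))L_i(P')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Some morphism defined on $N_S(P)$ maps $P$ to a fully normalized subgroup. By (\ref{frat}), it carries each $\E_j$, $j\in I(P)$, to a component of $\F$. So, except in (iii), we may assume that $P$ is fully normalized. Then $\E_i$ is a direct factor of $N_{F^*(\F)}(P)$, which is normal in $N_\F(P)$ by \cite[(8.24)]{A11}. Thus $\E_i$ is a component of $N_\F(P)$. By Lemma \ref{comp} and the minimality of $G$, it is the fusion system of a $2$-component $L_i(P)$ of $N_G(P)$. This is also a $2$-component of $C_G(P)$.

If $g\in N_G(P)$ and $T_i^g\le N_S(P)$, then (\ref{frat}), applied to $PT_i$, shows that $T_i^g=T_j$ with $j\in I(P)$. This gives (i). Part (ii) follows from Lemma \ref{Z}.

In (iii) we may assume that $P\trianglelefteq P'$. By (ii), $D:=C_{L_i(P)}(P')$ covers $L_i(P)/O(L_i(P))$. Also $D$ contains $T_i$ and is subnormal in $C_G(P')$. Hence $O^{2'}(D)=L_i(P')$.
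\end{proof}

Fix $i$ and set $L_i:=L_i(T^i)$. For $1\ne P\le T_i$, let
\[
N(P):=\prod_{j\ne i}L_j(P),\qquad D(P):=C_{C_G(P)}\bigl(N(P)/O(N(P))\bigr).
\]
Both groups are normal in $N_G(P)$, and $N(P)$ is the normal closure of $N(T_i)$ in $C_G(P)$. Hence $D(P)^g=D(P^g)$ for $g\in N_G(T_i)$. We write $D(b)$ for $D(\langle b\rangle)$, and similarly for $N$ and $L_j$. For involutions $a\in T^i$ and $b\in T_i$, set
\[
O_a:=O(C_G(a)),\qquad \theta_i(a):=[O_a,b]\,(O_a\cap D(b)).
\]

\begin{lemma}\label{theta}
Let $a,a'\in T^i$ be commuting involutions.
\begin{enumerate}
\item[(i)] $\theta_i(a)$ does not depend on $b$. It is a normal subgroup of $O_aL_i$ containing $[O_a,L_i]$.
\item[(ii)] $\theta_i(a)\cap C_G(a')\le\theta_i(a')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $X:=O_a$, let $B\le T_i$ be a four-group, and let $b\in B^\#$. By Lemma \ref{LiP}, $B\le D(b)$ and $D(B)=D(b)\cap C_G(B)$. Hence
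\[
X\cap D(b)=[C_X(b),B]\,(X\cap D(B)),
\]
and Lemma \ref{coprime} gives $C_{[X,B]}(B)\le D(B)$. So the group $\Theta:=[X,B](X\cap D(B))$ satisfies $C_\Theta(B)=X\cap D(B)$ and $C_\Theta(b)=X\cap D(b)$. Therefore $\Theta=[X,b](X\cap D(b))$. Thus commuting involutions of $T_i$ define the same group $\theta_i(a)$. Comparing with an involution of $Z(T_i)$ gives the independence of $b$.

Since $X=[X,b]C_X(b)$, we have $\theta_i(a)\trianglelefteq X$. Also, $\theta_i(a)$ is normalized by $N_{L_i}(T_i)$ and by $C_{L_i}(b)$ for all involutions $b\in T_i$. These groups generate a subgroup containing $O(L_i)$. As $L_i/O(L_i)$ is not a Bender group, this subgroup is $L_i$ by Theorem \ref{groups} (iii). Finally, $b$ centralizes $X/\theta_i(a)$, and so does $L_i=\langle b^{L_i}\rangle$.

(ii) Let $J:=\theta_i(a)\cap C_G(a')$. Then $J=[J,b]C_J(b)$ and $C_J(b)\le D(b)$. So it suffices to show that the image $\overline J$ of $J$ in $\Cb(a')$ is trivial. We show that it centralizes $F^*(\Cb(a'))$.

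We have $\overline J\le O(C_{\Cb(a')}(a))$. So $\overline J$ centralizes $O_2(\Cb(a'))$ by the $A\times B$-lemma, and it centralizes each component which is centralized by $a$. One such component is $\overline{L_i(a')}$, which contains $b$. Thus $\overline J=\overline{C_J(b)}$.

Any other component of $\Cb(a')$ is centralized by $b$. So it is the image $\overline K$ of a $2$-component $K$ of $C_G(\langle a',b\rangle)$. Write $E(\Cb(b))=N_1\times N_2$, where $N_1$ is the image of $N(b)$. Then $a,a'\in N_1$. By $L$-balance, the image of $K$ in $\Cb(b)$ is a $2$-component of $C_{N_1}(a')\times N_2$, so it lies in $N_1$ or in $N_2$. In the first case, $[K,C_J(b)]\le O(C_G(b))$. So $[\overline K,\overline J]$ has odd order and is therefore trivial. In the second case, $[K,a]\le O(C_G(b))$. So $a$ centralizes $\overline K$, and hence so does $\overline J$.
\end{proof}

\begin{lemma}\label{one}
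The case $k\ge3$ does not occur.
\end{lemma}

\begin{proof}
As $k\ge3$, we have $m(T^i)\ge4$, and $Z(T^i)$ contains a four-group. So Lemma \ref{theta} and the signalizer functor theorem show that $W_i:=\langle\theta_i(u)\mid u\in U^\#\rangle$ has odd order and does not depend on the four-group $U\le T^i$. It contains every $\theta_i(a)$ and is normalized by $L_i$. Set $K_i:=O^{2'}(W_iL_i)$. Then $T_i\in\Syl_2(K_i)$, and $N_G(T)$ permutes the $K_i$. We have $L_i(a)=O^{2'}(O_aL_i)\le\theta_i(a)L_i$ by Lemma \ref{theta} (i). Hence
\[
L_i\le L_i(P)\le K_i\qquad\text{for all }1\ne P\le T^i.
\]

\step{1}{$N_G(T_i)$ normalizes $K_i$.}
Let $X:=N_G(T_i)$, and let $P\le T^i$ with $m(P)\ge2$. Then $N_X(P)$ normalizes $W_i$ and $L_i(P)$, and hence $K_i$. These normalizers generate $X$. Indeed, they generate a group containing $O(X)$ because $m(T^i)\ge3$. For $j\ne i$ and $l\ne i,j$, we have $L_j(T_i)\le O(X)C_X(T_l)$ by Lemma \ref{LiP} (iii). Finally, $X=N(T_i)N_X(T^i)$ by the Frattini argument.

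\step{2}{$K_j$ normalizes $K_i$ for $j\ne i$.}
By (1), $L_j$ normalizes $K_i$. Let $l\ne i,j$, and let $U\le T_l$ be a four-group. For $u\in U^\#$, we have $O_u=[O_u,T_i]C_{O_u}(T_i)\subseteq W_iN_G(T_i)$. So $O_u$ normalizes $K_i$, and hence so does $W_j$.

\step{3}{Conclusion.}
Set $K:=K_1\cdots K_k$ and $M:=N_G(K)$. Then $N_G(T)\le M$. Since $K_1$ is a proper normal subgroup of $K$, we have $M\ne G$.

Let $1\ne P\le T$ with $I:=I(P)\ne\emptyset$, and let $T_I:=\prod_{i\in I}T_i$. By Lemma \ref{LiP} (i) and the Frattini argument, $N_G(P)\subseteq KN_G(T_I)$. In the same way, $N_G(T_I)\subseteq KN_G(T)$. Hence $N_G(P)\le M$.

Let $z\in T_1$ be an involution. Then $C_G(z)\le M$. By (\ref{frat}), each element of $z^G\cap S$ lies in some $T_j$ and is $M$-conjugate to $z$. So $z^G\cap M=z^M$. If $z\ne u\in z^G\cap C_G(z)$, then $uz$ is $M$-conjugate to an element of some $T_jT_l$, whence $C_G(uz)\le M$. By Theorem \ref{groups} (v), $G$ is a Bender group, a contradiction.
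\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
We have shown that $F^*(\F)$ is a known simple system. As $\F=O^2(\F)$, it is not a Benson--Solomon system by Theorem \ref{fus} (iii). By Theorem \ref{fus} (ii), $\F$ is realized by a core-free group $Y$ with known components. Lemmas \ref{comp} and \ref{O2} show that $F^*(Y)$ is simple and not a Goldschmidt group.

Let $x\in S$ be a fully centralized involution. Since $Y$ satisfies (\ref{CK}), all components of $C_\F(x)$ are known. By Lemma \ref{comp}, each component of $\Cb(x)$ is a Goldschmidt group or has a fusion system with a known component. By the minimality of $G$, it is known.
\end{proof}

\section{The almost simple case: Preliminary discussion and notation}\label{setup}
We first record the sufficiency part of Theorem \ref{A}.

\begin{lemma}\label{if}
If $H\approx H^*$, then $\F(H)\cong\F(H^*)$.
\end{lemma}

\begin{proof}
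We have $a\sim b$ if and only if $a$ and $b$ generate the same closed subgroup of $\mathbb Z_2^\times$. Likewise, $(a^2-1)_2=(b^2-1)_2$ if and only if $\{-1,a\}$ and $\{-1,b\}$ do. So, for the relations (i) and (ii) of the introduction, \cite[Theorem A]{BMO} shows that the universal versions of the groups have isomorphic fusion systems. It remains to factor out the centers.

For $G_2(q)$ and ${}^3D_4(q)$, see \cite[Example 4.5]{BMO}. For $PSL_3(3)$ and $M_{11}$, see \cite[Proposition 4.2]{K}. The groups ${}^2G_2(q)$ and $J_1$ have elementary abelian Sylow $2$-subgroups of order $8$ with automizer of order $21$. Finally, a $2$-subgroup of $A_{2n+1}$ with two fixed points has at least three, so its centralizer is transitive on its fixed points. Hence $A_{2n}$ controls $2$-fusion in $A_{2n+1}$.
\end{proof}

Until the end of Section \ref{spor}, we assume the following.

\begin{hypothesis}\label{hyp}
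$G$ is a simple group satisfying (\ref{CK}). The group $Y$ is almost simple, and its socle $H$ is known and not a Goldschmidt group. Moreover, $S$ is a Sylow $2$-subgroup of both $G$ and $Y$, and $\F:=\F_S(G)=\F_S(Y)$.
\end{hypothesis}

\begin{theorem}\label{ident}
$G$ is known, and $G\approx H$.
\end{theorem}

The proof is by induction on $|S|$ and occupies Sections \ref{odd}--\ref{spor}. Note that $O^2(Y)=Y$ by the focal subgroup theorem. So $Y/H$ has odd order if $\Out(H)$ is $2$-nilpotent, and $Y=H$ if $\Out(H)$ is a $2$-group. By Lemma \ref{O2}, $O_2(\F)=1$, so $G$ is not a Goldschmidt group.

When studying $\Cb(x)$, we always take $x\in S$ fully centralized. Then $\Cb(x)$ and $C_Y(x)/O(C_Y(x))$ are core-free groups with known components and with the same fusion system on $C_S(x)$.

We call an involution $x$ \textit{good} if $\Cb(x)$ has no component. We also apply this word to the conjugates of $x$ in $Y$. By $L$-balance, we have the following.
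\begin{equation}\tag{$**$}\label{goodacts}
\parbox{0.85\textwidth}{A good involution in $C_G(x)$ normalizes each component of $\Cb(x)$ and centralizes none of them.}
\end{equation}

\begin{lemma}\label{good}
Let $x$ be an involution such that $P:=F^*(C_Y(x))$ is a $2$-group, and set $\Gamma(x):=O(C_Y(x)/P)$. Then each component $L$ of $\Cb(x)$ is a Goldschmidt group, and $N_L(T)/TC_L(T)$ embeds in $\Gamma(x)$ for $T\in\Syl_2(L)$. Moreover, $x$ is good in each of the following cases.
\begin{enumerate}
\item[(i)] $\Gamma(x)=1$, or $\Gamma(x)$ centralizes a good involution in $Z(P)$.
\item[(ii)] $\Gamma(x)$ is a $3$-group, and $|P:C_P(\lambda)|>4$ for each element $\lambda$ of order $3$ in the preimage of $\Gamma(x)$.
\item[(iii)] $P$ is nonabelian, $\Phi(P)=Z(P)=[y,P]$ for all $y\in P\setminus Z(P)$, and $H$ is neither $M_{11}$ nor isomorphic to a group of Lie type in odd characteristic.
\end{enumerate}
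\end{lemma}

\begin{proof}
We have $P=O_2(C_\F(x))$ and $\Out_{C_\F(x)}(P)\cong C_Y(x)/P$. By Lemma \ref{comp}, $L$ is a Goldschmidt group. Let $T$ and $\Lambda$ be attached to $L$ as in Lemma \ref{O2}. The image of $\Lambda$ in $C_Y(x)/P$ is subnormal of odd order, so it lies in $\Gamma(x)$.

Case (i) now contradicts $\Lambda\ne1$ or (\ref{goodacts}), since $C_P(\Lambda)=C_P(L)$. In case (ii), we get $|\Lambda|=3$ and $|P:C_P(\Lambda)|=|T:Z(L)|=4$, a contradiction.

Assume (iii). As $\Lambda$ acts faithfully on $P/\Phi(P)$, there is some $y\in T\setminus Z(P)$. For each such $y$, we have $Z(P)=[y,P]=[y,T]$. So $x\in Z(L)$ and $[y,T]=T'$. In a Sylow $2$-subgroup $T_0$ of $Sz(8)$, elements $y$ of order $4$ satisfy $|[y,T_0]|=4<|T_0'|$. Hence $L\cong SL_2(r)$ and $T\cong Q_8$. Let $N$ be the preimage of $\Lambda\Inn(P)$ in $C_Y(x)$. Then $O^2(N)\cong SL_2(3)$ is subnormal in $C_Y(x)$ and contains $x$. This contradicts Theorem \ref{cit} (i) for $Y$.
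\end{proof}

\section{Groups of Lie type in odd characteristic}\label{odd}
Suppose that $H$ is $A_7$ or $PSL_2(q)$ with $q$ odd. Then $S$ is dihedral. By \cite{GW65}, $G$ is $A_7$ or $PSL_2(q^*)$ with $q^*$ odd, and comparing $|S|$ gives $G\approx H$. If $H=M_{11}$, then $Y=H$, and we may replace $H$ by $PSL_3(3)$.

So let $H$ be of Lie type over $\mathbb F_q$, $q$ odd, and not of type $A_1$ or ${}^2G_2$. Its \textit{fundamental subgroups} are the long root subgroups $SL_2(q)$, and their involutions are called \textit{classical}. A fundamental subgroup is subnormal in the centralizer of its involution. The structure of involution centralizers is taken from \cite[Theorem 4.2.2 and Table 4.5.1]{GLS3}.

\begin{lemma}\label{SL2}
Let $z\in S$ be a fully centralized involution, and let $K\cong SL_2(r)$, $r$ odd, be a subnormal subgroup of $C_Y(z)$ containing $z$. Set $Q:=S\cap K$. Then either $Q$ is a Sylow $2$-subgroup of a component of $\Cb(z)$, or $Q_8\cong Q\le O_2(\Cb(z))$. If $F^*(C_G(z))$ is a $2$-group, then $z$ lies in a subnormal subgroup $SL_2(3)$ of $C_G(z)$.
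\end{lemma}

\begin{proof}
If $|Q|\ge16$, this follows from Lemma \ref{comp} (iii). Let $|Q|=8$ and $P:=O_2(C_\F(z))$. We apply Lemma \ref{O2} to $C_Y(z)/O(C_Y(z))$. It shows that an element of order $3$ of $N_K(Q)$ induces an automorphism $\alpha$ of $P$ such that $[P,\alpha]=Q$ and $\langle\alpha\rangle\Inn(P)$ is subnormal in $\Aut_{C_\F(z)}(P)$. (For $r=3$, note that $K$ centralizes the components and is normalized by each normal $2$-subgroup.) The last assertion follows as at the end of the proof of Lemma \ref{good}.

Now write $P=O_2(\Cb(z))T_1\cdots T_m$ by Lemma \ref{O2}. The automorphism $\alpha$ is induced by a $3$-element of $\Cb(z)$. It normalizes each $T_j$, for otherwise $|[P,\alpha]|\ge16$. It acts nontrivially on one of the factors, and this factor contains $Q$. Suppose that the factor is $T_j$. Then $z\in Z(L_j)$, so $L_j$ is not simple. An automorphism of order $3$ of $Sz(8)$ which normalizes a Sylow $2$-subgroup has centralizer of index $16$ in it. So $L_j$ is not a cover of $Sz(8)$. Hence $|T_j|=8$ and $T_j=Q$.
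\end{proof}

\begin{proposition}\label{oddknown}
$G$ is of Lie type in odd characteristic or is $M_{11}$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{SL2} to a fundamental subgroup $K$. By Theorem \ref{cit} (i), we may assume that $Q_8\cong Q\le O_2(\Cb(z))$. We verify the hypotheses of Theorem \ref{cit} (ii) for the subnormal subgroup $QO(C_G(z))$ of $C_G(z)$.

The conjugates of $Q$ in $\Cb(z)$ lie in $C_S(z)$. So they are the groups $S\cap K^y$ with $y\in C_Y(z)$, and distinct ones commute. By Sylow's theorem, it remains to show that each $k\in C_S(z)$ which is $Y$-conjugate to an element of order $4$ of $K$ normalizes every $K^y$.

Since $k\in C_H(z)$, this is clear if $K\trianglelefteq C_H(z)$. Otherwise $H\cong P\Omega(V)$ for an orthogonal space $V$ of dimension at least $5$. Then $z$ is the image of the involution $\hat z$ whose $(-1)$-eigenspace is a $4$-space $U$ of plus type. The $K^y$ are factors $SL_2(q)$ of $\Omega(U)$ or, when $H\cong P\Omega_8^+(q)$, of $\Omega(U^\perp)$. As $k$ lies in a fundamental subgroup, it has a preimage $\hat k$ with eigenvalues $i,i,-i,-i,1,\dots,1$, where $i^2=-1$. So $\hat k$ is not conjugate to $-\hat k$, and hence it commutes with $\hat z$. Having no eigenvalue $-1$, it lies in $SO(U)\times SO(U^\perp)$. Therefore it normalizes every $K^y$.

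By Theorem \ref{cit} (ii), we only have to exclude $M_{12}$, $Sp_6(2)$ and $\Omega_8^+(2)$. In these groups, an involution centralizer containing $Q_8$ has a $2$-group as its generalized Fitting subgroup. So they are excluded by Lemma \ref{SL2} and Theorem \ref{cit} (i).
\end{proof}

\begin{proposition}\label{oddequiv}
$G\approx H$.
\end{proposition}

\begin{proof}
By Proposition \ref{oddknown} and Theorem \ref{fus} (i), $\F$ is simple. So $\F=\F(H)$, and we may take $Y=H$. By Lemma \ref{if}, we may assume that $G$ and $H$ are both of Lie type over fields of odd order greater than $3$. Then $C/E(C)$ is $2$-nilpotent for each involution centralizer $C$ in $G$ or $H$. The group $Q$ of Lemma \ref{SL2} lies in the hyperfocal subgroup of $C_\F(z)$, and hence in $E(\Cb(z))$. So the second alternative of that lemma does not occur. The same holds with $G$ and $H$ interchanged.

An involution $z$ of $H$ is classical if and only if it lies in a component of $C_H(z)$ with quaternion Sylow $2$-subgroups. These Sylow subgroups then have order $a:=(q^2-1)_2$. Let $r$ be the number of such components. At most one component of $C_H(z)$ is not of type $A_1$; let $J$ be its simple quotient, if it exists. These invariants are as follows.
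\[
\begin{array}{l|c|l}
H&r&J\\\hline
PSL_3^\varepsilon(q)&1&\text{none}\\
PSL_n^\varepsilon(q),\ n\ge5&1&PSL^\varepsilon_{n-2}(q)\\
PSp_{2n}(q),\ n\ge3&1&PSp_{2n-2}(q)\\
F_4(q),\ E_6^\varepsilon(q),\ E_7(q),\ E_8(q)&1&PSp_6(q),\ PSL_6^\varepsilon(q),\ P\Omega_{12}^+(q),\ E_7(q)\\
P\Omega_n^\varepsilon(q),\ n\ge9&2&P\Omega^\varepsilon_{n-4}(q)\\
G_2(q),\ {}^3D_4(q),\ PSp_4(q)&2&\text{none}\\
PSL_4^\varepsilon(q),\ \Omega_7(q),\ P\Omega_8^-(q)&2&\text{none}\\
P\Omega_8^+(q)&4&\text{none}
\end{array}
\]
By the first paragraph, $z$ is classical in $G$, with the same values of $a$ and $r$. By Lemma \ref{comp} (iii) and induction, $G$ and $H$ have the same $J$ up to $\approx$. Set $b:=(q-\varepsilon)_2\in\{2,a/2\}$, and note that $(a,b)$ determines $\varepsilon q$ up to $\sim$. Four ambiguities remain.

First, for $PSL_3^\varepsilon(q)$ we have $|S|=ab$, which determines $b$.

Second, $|PSp_8(q)|_2=4a^4$, whereas $|F_4(q)|_2=8a^4$.

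Third, some involution centralizer in $E_6^\varepsilon(q)$ has a component of type $D_5$, while all such components in $PSL_8^\varepsilon(q)$ have type $A$. So Lemma \ref{comp} (iii) and induction separate these two families.

Finally, suppose that $r=2$ and $J$ does not exist. For $G_2(q)$, ${}^3D_4(q)$ and $PSp_4(q)$, we have $|S|=a^2$. For $PSL_4^\varepsilon(q)$, we have $|S|=2a^2$ if $b=2$ and $|S|=a^3/4$ if $b=a/2$. For $\Omega_7(q)$ and $P\Omega_8^-(q)$, the orders are $a^3$ and $2a^3$. As $a\ge8$, the only coincidence among these five values is $2a^2=a^3/4$ for $a=8$. The groups $G_2(q)$ and $PSU_4(3)$ have one class of involutions, while $PSp_4(q)$ and $PSL_4(3)$ have two. This completes the proof.
\end{proof}

\section{Groups of Lie type in characteristic $2$}\label{even}
Let $H$ be of Lie type over $\mathbb F_q$, $q$ even, and of Lie rank at least $2$. We exclude $PSL_3(2)$, $Sp_4(2)'$, $G_2(2)'$ and $PSU_4(2)$, which were treated in Section \ref{odd}. We also exclude $PSL_4(2)\cong A_8$ and ${}^2F_4(2)'$, which are treated in Section \ref{spor}.

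The group $Y/H$ has odd order. By the Borel--Tits theorem \cite[Corollary 3.1.4]{GLS3}, $F^*(C_Y(P))$ is a $2$-group for each $1\ne P\le S$. So Lemma \ref{good} applies to all involutions. The centralizers of involutions in $H$ are described in \cite{AS}.

We will use the following remark. Let $H$ be $Sp_{2n}(q)$, $F_4(q)$, ${}^2F_4(q)$, $G_2(q)$ or $PSU_4(q)$. Then $Y=H\Phi$ for a group $\Phi$ of standard field automorphisms, and each class of involutions has a representative $x$ centralized by $\Phi$. Suppose that $C_H(x)/O_2(C_H(x))$ is $Sp_{2m}(q)\ne Sp_2(2)$ or $Sz(q)$. Then $\Phi$ acts faithfully on this group by field automorphisms, and so $\Gamma(x)=1$.

\begin{lemma}\label{long}
Long root involutions are good.
\end{lemma}

\begin{proof}
Let $z$ be a long root involution and $P:=O_2(C_H(z))$. If $H$ is $Sp_{2n}(q)$, $F_4(q)$ or ${}^2F_4(q)$, then $C_H(z)/P$ is $Sp_{2n-2}(q)$, $Sp_6(q)$ or $Sz(q)$, so $\Gamma(z)=1$. In the other cases, $P$ is special with center of order $q$, and commutation induces a nondegenerate $\mathbb F_q$-bilinear form on $P/Z(P)$. So Lemma \ref{good} (iii) applies.
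\end{proof}

\begin{lemma}\label{rank2good}
If $H$ has Lie rank $2$, then all involutions are good.
\end{lemma}

\begin{proof}
Let $x$ be an involution which is not a long root involution, and let $P:=O_2(C_H(x))$. There is no such $x$ in $PSL_3(q)$.

If $H$ is $Sp_4(q)$, $PSU_4(q)$, $G_2(q)$ or ${}^2F_4(q)$, then $q\ge4$ and $C_H(x)/P\cong SL_2(q)$, so that $\Gamma(x)=1$. The one exception is the class of $Sp_4(q)$ with $C_Y(x)=S\Phi$. There $\Phi$ centralizes a long root involution in $Z(S)$, and Lemma \ref{good} (i) applies.

If $H={}^3D_4(q)$, then $|P|=q^9$ and $C_H(x)/P\cong SL_2(q)$. The standard field automorphisms act on this quotient with kernel of order $3$, so $\Gamma(x)$ is a $3$-group. Each $\lambda\in\Aut(H)$ of order $3$ satisfies $|C_H(\lambda)|_2\le q^6$. So Lemma \ref{good} (ii) applies.

Let $H=PSU_5(q)$. Then $P$ is the unipotent radical of the stabilizer of a totally isotropic $2$-space, and $C_{PGU_5(q)}(x)/P\cong GU_2(q)$. This group acts naturally on $P/Z(P)$, and by conjugation on the space $Z(P)$ of Hermitian $2\times2$ matrices. If $q\ge4$, then $\Gamma(x)\le Z(GU_2(q))$ centralizes $Z(P)$, which contains long root involutions. If $q=2$, then $\Gamma(x)$ is a $3$-group. An element of order $3$ of $GU_2(2)$ is either scalar, and then fixed-point-free on $P/Z(P)$, or acts nontrivially on both $P/Z(P)$ and $Z(P)$. So Lemma \ref{good} (i) or (ii) applies.
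\end{proof}

\begin{lemma}\label{noL2}
Suppose that $H$ has Lie rank at least $3$. Then no group $\Cb(t)$ has a component $L$ with $L/Z(L)\cong PSL_2(r)$, $r$ odd.
\end{lemma}

\begin{proof}
Otherwise $r\equiv\pm3\bmod8$, and $\Aut(L)$ has dihedral Sylow $2$-subgroups. Let $E\le C_S(t)$ be an elementary abelian group generated by good involutions. By (\ref{goodacts}), $E$ normalizes $L$, and $C_E(L)$ is a subgroup of index at most $4$ containing no good involution. So it suffices to find such a group $E$ in $C_H(t)$ in which each subgroup of index at most $4$ contains a good involution. For a classical group, let $V$ be the natural module.

\medskip
\textit{Case 1: $H=PSL_n(q)$.} Fix $0\ne v\in[V,t]$. Let $E$ be the group of transvections with center $\langle v\rangle$ whose axis contains $[V,t]$. It centralizes $t$, consists of long root elements, and has order at least $q^{\lceil n/2\rceil}\ge8$.

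\medskip
\textit{Case 2: $H=PSU_n(q)$, or $H=Sp_{2n}(q)$ with $q\ge4$.} Let $W$ be a maximal totally isotropic subspace containing $[V,t]$. Then $W\le C_V(t)$ and $\dim_{\mathbb F_2}W\ge6$. The maps $\tau_w:v\mapsto v+(v,w)w$, $w\in W$, generate an elementary abelian group $E$ centralizing $t$. The composite of $w\mapsto\tau_w$ with a homomorphism $E\to\mathbb F_2^2$ is a pair of quadratic forms over $\mathbb F_2$. By the Chevalley--Warning theorem, it has a nontrivial zero. So the kernel of the homomorphism contains a long root involution.

\medskip
\textit{Case 3: the remaining groups.} We find an elementary abelian group $E_0\trianglelefteq S$ of order at least $2^5$ all of whose involutions are good. Then $E:=C_{E_0}(t)$ has order at least $8$, as required.

Let $\alpha_0$ be the highest root, and let $-\alpha_0,\alpha_1,\dots,\alpha_{j-1}$ be a path of long roots in the extended Dynkin diagram, fixed pointwise by the twisting. The root groups for the roots $\alpha_0-\alpha_1-\dots-\alpha_i$, $0\le i<j$, generate a normal subgroup of $S$ of order $q^j$ consisting of long root elements. We can take $j=5$ for $E_6(q)$, $E_7(q)$ and $E_8(q)$, and $j=3$ for $\Omega^\pm_{2n}(q)$, $F_4(q)$ and ${}^2E_6(q)$. This leaves $\Omega^\pm_{2n}(2)$, $F_4(2)$, ${}^2E_6(2)$ and $Sp_{2n}(2)$.

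In these groups, there is a maximal parabolic subgroup whose unipotent radical has as its center $E_0$ an orthogonal module for $\Omega^\pm_{2n-2}(2)$, $\Omega_7(2)$, $\Omega_8^-(2)$ or $\Omega_{2n-1}(2)$, respectively. Let $x\in E_0^\#$ not be a long root involution, and set $P:=O_2(C_H(x))$.
\begin{itemize}
\item For $\Omega_{2n}^\pm(2)$, $n\ge4$, we have $C_Y(x)/P\cong Sp_{2n-4}(2)$, as triality does not fix the class of $x$. For $F_4(2)$, we have $C_Y(x)/P\cong Sp_6(2)$ or $Sp_4(2)$. So $\Gamma(x)=1$.
\item For ${}^2E_6(2)$, we have $Z(P)=E_0$, and $C_Y(x)/P$ is $Sp_6(2)$ or $Sp_6(2)\times3$. The factor of order $3$ is central in the Levi subgroup and centralizes $E_0$. So Lemma \ref{good} (i) applies.
\item For $Sp_{2n}(2)$, $\Gamma(x)$ is a $3$-group. The group $C_H(x)$ lies in the stabilizer $U(SL_2(2)\times Sp_{2n-4}(2))$ of the $2$-space $[V,x]$, and $U\le P$. As a module, $U$ has two factors: the symmetric $2\times2$ matrices, and the tensor product of the two natural modules. An element $\lambda$ of order $3$ either acts nontrivially on both, or has a commutator space of dimension at least $4$ on the second. Hence $|P:C_P(\lambda)|\ge16$, and Lemma \ref{good} (ii) applies.\qedhere
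\end{itemize}
\end{proof}

The group $S$ has a normal elementary abelian subgroup of order $8$. So Lemmas \ref{rank2good}, \ref{noL2} and \ref{balance} show that all involution centralizers of $G$ are core-free. By Theorem \ref{fus} (iv), for each good involution $x$ there is an isomorphism $C_Y(x)\to C_G(x)$ which is the identity on $C_S(x)$.

Fix a long root involution $z\in Z(S)$. Each centric subgroup $P$ contains $z$, whence $C_G(P)\cong C_Y(P)=Z(P)$. So Theorem \ref{fus} (v) applies. Let $\mathcal U$ be the set of unipotent radicals of the proper parabolic subgroups of $H$ containing $S$. We obtain compatible isomorphisms $\rho_U:N_Y(U)\to N_G(U)$ for $U\in\mathcal U$.

\begin{proposition}
If $H$ has Lie rank at least $3$, then $G\cong H$.
\end{proposition}

\begin{proof}
By Tits' theorem \cite[Section 13]{Ti}, $H$ is the universal completion of the amalgam of the groups $N_H(U)$, $U\in\mathcal U$. So the $\rho_U$ induce an embedding of $H$ in $G$ which is the identity on $S$. Its image is $H_0:=\langle O^{2'}(N_G(U))\mid U\in\mathcal U\rangle$.

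Let $M:=N_G(H_0)$. As $N_G(S)$ permutes $\mathcal U$, it lies in $M$. By the Frattini argument, $N_G(U)\le M$ for all $U\in\mathcal U$. Since $O_2(C_G(z))\in\mathcal U$, we get $C_G(z)\le M$. Also $z^G\cap S=z^Y\cap S=z^H\cap S$, so $z^G\cap M=z^M$. Since $G$ is not a Bender group and $H$ is not alternating, Theorem \ref{groups} (vi) gives $M=G$. Hence $G=H_0$.
\end{proof}

\begin{proposition}
If $H$ has Lie rank $2$, then $G\cong H$.
\end{proposition}

\begin{proof}
Suppose that $H=PSL_3(q)$. Then each involution centralizer of $G$ has a normal Sylow $2$-subgroup. By \cite{Su}, such a simple group has dihedral Sylow $2$-subgroups, or is a Bender group, or is $PSL_3(2^m)$. Hence $G\cong H$.

In all other cases, $Y$ has at least two classes of involutions. Let $x_1,\dots,x_l$ be fully centralized representatives of the classes. Thompson's order formula \cite[45.6]{FGT} states that
\[
|G|=|C_G(x_1)|\,|C_G(x_2)|\sum_i n_i/|C_G(x_i)|,
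\]
where $n_i$ counts the pairs $(u,v)\in x_1^G\times x_2^G$ with $x_i\in\langle uv\rangle$. These pairs lie in $C_G(x_i)$. The isomorphisms $C_Y(x_i)\to C_G(x_i)$ are the identity on Sylow $2$-subgroups, so they respect the classes of involutions. Thus $|G|=|Y|$.

Let $\mathcal U=\{S,U_1,U_2\}$, $P_i:=N_Y(U_i)$ and $B:=N_Y(S)$. The coset graph $\Delta$ of $Y$ with respect to $P_1$ and $P_2$ is a generalized $m$-gon with valencies at least $3$. Let $\Delta'$ be the coset graph of $G_0:=\langle N_G(U_1),N_G(U_2)\rangle$ with respect to these two subgroups. Their intersection is $N_G(S)$, because $S=U_1U_2$. So $\Delta$ and $\Delta'$ are both covered, equivariantly, by the tree of $P_1*_BP_2$.

An \textit{$s$-arc} is a path with $s$ edges and without backtracking. In $\Delta$, the group $S$ is transitive on the $(m+1)$-arcs which begin with the base edge in a given direction. Arcs lift uniquely to the tree, so the same holds in $\Delta'$. Hence $G_0$ is transitive on the $(m+1)$-arcs of $\Delta'$ starting at vertices of a given type.

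We now use Tutte's argument to bound the girth $g$ of $\Delta'$. Since some $g$-arcs are closed and others with the same initial vertex are not, we have $g>m+1$. So each $(m+1)$-arc lies on a cycle of length $g$. Two such arcs which differ only in the last edge lie on distinct cycles of length $g$ with $m$ common edges. Hence $g\le2(g-m)$, that is, $g\ge2m$.

Therefore the number of vertices of $\Delta'$ within distance $m-1$ of an end of the base edge equals the number of all vertices of $\Delta$. As $|G_0|\le|G|=|Y|$, we conclude that $G_0=G$ and that $\Delta'$ has diameter $m$. So $\Delta'$ is a generalized $m$-gon, and $S$ is transitive on the apartments containing the base edge. Thus $G$ has an irreducible BN-pair $(B',N')$ of rank $2$ with $B'=N_G(S)=S(B'\cap N')$.

By the theorem of Fong and Seitz \cite{FS}, a simple group with such a split BN-pair is a group of Lie type of rank $2$ with its natural BN-pair. The number $m$ and the valencies determine this group, so $G\cong H$.
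\end{proof}

\section{Alternating groups}\label{alt}
Let $H=A_n$ with $n\ge12$. Then $Y=H$, and by Lemma \ref{if} we may assume that $n$ is even. A four-group in an alternating group is \textit{natural} if it moves exactly four points. The natural four-groups $V_1,\dots,V_k$ in $S$ have disjoint supports, and $k=\lfloor n/4\rfloor\ge3$. We call their conjugates in $G$ \textit{root four-groups}, and we call the involutions in these \textit{root involutions}. Set $A:=V_1V_2$.

\begin{lemma}\label{altcent}
The following hold.
\begin{enumerate}
\item[(i)] Let $V$ be a root four-group and $t\in V^\#$. Then $\Cb(t)$ has normal subgroups $V$ and $L\cong A_m$, where $m\in\{n-4,n-3\}$, and $\Cb(t)/V\cong S_m$. The images of the root four-groups other than $V$ which centralize $V$ are the natural four-groups of $L$.
\item[(ii)] Let $s\in A\setminus(V_1\cup V_2)$. Then $A$ centralizes $E(\Cb(s))$, and $V_3\le F^*(\Cb(s))$.
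\end{enumerate}
\end{lemma}

\begin{proof}
(i) We may assume that $t$ is fully centralized and $V\le S$. We have $C_H(t)=(V\times A_{n-4}).2$. By Lemma \ref{comp} (iii) and induction, $\Cb(t)$ has a component $L\cong A_m$ with the same fusion system as $A_{n-4}$. Its Sylow subgroup is the hyperfocal subgroup of $C_\F(t)$, so it is the only component. Applying Lemma \ref{Z} in both groups, we see that $V$ is a Sylow $2$-subgroup of the centralizer of $L$. This centralizer is core-free and centralizes $t$, so it is $V$. Hence $\Cb(t)/V\cong S_m$.

It remains to see that the natural four-groups of $A_d$, $d=n-4$, are determined by its fusion system $\D$. If $d\ge10$, they are the groups $O_2(C_\D(y))$ of order $4$, where $y$ is an involution. If $d=8$, they are the hyperfocal subgroups of the systems $C_\D(y)$ with $y$ not $2$-central. (In both cases, this is up to conjugacy.)

(ii) After conjugating $V_1V_2V_3$, we may assume that $s$ is fully centralized. The group $C_H(s)$ contains $C_{A_8}(s)\times A_{n-8}$ with index $2$. Here $C_{A_8}(s)=Q.S_3$ with $|Q|=32$, and its elements of order $3$ have centralizer of index $16$ in $Q$. By Lemma \ref{O2}, $P:=O_2(C_\F(s))$ is $Q$ if $n\ge14$ and is $Q\times V_3$ if $n=12$. Its automizer in $C_\F(s)$ is a $\{2,3\}$-group. So a Goldschmidt component of $\Cb(s)$ has $|\Lambda|=3$ and $|P:C_P(\Lambda)|=4$, in the notation of Lemma \ref{O2}. This forces $n=12$ and $[P,\Lambda]=V_3$.

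Together with Lemma \ref{comp} (iii), this leaves two possibilities. Either $n=12$ and $F^*(\Cb(s))=P$, or $\Cb(s)$ has a unique component, whose fusion system is that of $A_{n-8}$. In the second case, $A$ centralizes the component by Lemma \ref{Z}.
\end{proof}

\begin{lemma}\label{altunique}
If a subgroup $M$ of $G$ contains $S$, all $N_G(V_i)$ and all $O(C_G(a))$, $a\in A^\#$, then $M=G$.
\end{lemma}

\begin{proof}
For distinct $i,j,l$, the groups $V_i$ and $V_j$ are conjugate in $C_G(V_l)$. So all root four-groups in $M$ are $M$-conjugate. Hence $M$ contains the normalizer of each of its subgroups which contains a root four-group.

Let $t\in V_1^\#$. By Lemma \ref{altcent} (i), $C_G(t)\subseteq O(C_G(t))N_G(V_1)\subseteq M$. The support of a double transposition in $S$ is disjoint from that of some $V_l$. So this element is conjugate in $C_G(V_l)$ to an element of some $V_i$. Thus $t^G\cap M=t^M$.

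Let $s\in A\setminus(V_1\cup V_2)$ and $V_1V_2V_3\le R\in\Syl_2(C_G(s))$. Let $X$ be the preimage of $F^*(\Cb(s))$ in $C_G(s)$. The root four-groups in $R\cap X$ include $V_3$. They commute with $V_1$, so they generate a subgroup of $M$. Hence $R\le N_G(R\cap X)\le M$. By Lemma \ref{altcent} (ii), $X\subseteq O(C_G(s))C_G(V_1)R\subseteq M$. The Frattini argument gives $C_G(s)\le M$.

Let $t\ne u\in t^G\cap C_G(t)$. Computing in $A_n$, we see that either $ut$ is a root involution, or $u$ is $C_G(t)$-conjugate to an element of $V_2$. In both cases, $C_G(ut)\le M$. So $M=G$ by Theorem \ref{groups} (v).
\end{proof}

\begin{lemma}\label{altcore}
We have $O(C_G(a))=1$ for all $a\in A^\#$.
\end{lemma}

\begin{proof}
Let $a,b\in A^\#$. We claim that the centralizer of $b$ in $\Cb(a)$ is core-free. If $a\in V_1\cup V_2$, this holds since the image of $b$ in $S_m$ is trivial or a double transposition, and $m\ge8$. Otherwise, the core of this centralizer centralizes $F^*(\Cb(a))$ by Lemma \ref{altcent} (ii) and the $A\times B$-lemma, and so it is trivial.

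Thus $a\mapsto O(C_G(a))$ is a signalizer functor on $A$, and likewise on each $V_iV_j$. So $W:=\langle O(C_G(t))\mid t\in V_i^\#\rangle$ has odd order, is independent of $i$, and contains $O(C_G(a))$. Lemma \ref{altunique} gives $N_G(W)=G$, whence $W=1$.
\end{proof}

\begin{proposition}
$G\cong A_N$, where $N:=m+4\in\{n,n+1\}$.
\end{proposition}

\begin{proof}
Let $V_1^\circ$ and $V_2^\circ$ be the natural four-groups of $A_N$ on the first four and the last four points. Let $M_1$ and $M_2$ be their normalizers in $A_N$.

\step{1}{There are isomorphisms $\varphi_i:M_i\to N_G(V_i)$, $i=1,2$, which agree on $I:=M_1\cap M_2$.}
By Lemmas \ref{altcent} and \ref{altcore}, $C_G(V_i)=V_i\times L_i$ with $L_i\cong A_m$. Also $\Aut_G(V_i)\cong S_3$, and its involutions correspond to outer automorphisms of $L_i$. So the centralizer of $L_i$ in $N_G(V_i)$ is $A_4$, and $N_G(V_i)\cong(S_4\times S_m)\cap A_N$. By Lemma \ref{altcent} (i), we can choose both isomorphisms $\varphi_i$ to map $V_j^\circ$ to $V_j$ for $j=1,2$.

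Then $\varphi_1\varphi_2^{-1}$ induces an automorphism of $I$. It normalizes the three factors of $O^2(I)=A_4\times A_{N-8}\times A_4$ and permutes the natural four-groups of the middle factor. As $C_I(O^2(I))=1$, it is induced by an element of $S_4\times S_{N-8}\times S_4$. This element normalizes $M_2$, and we use it to adjust $\varphi_2$.

\step{2}{Each $\varphi_i$ maps the double transpositions in $M_i$ onto the root involutions in $N_G(V_i)$.}
This is clear for the elements centralizing $V_i^\circ$ and $V_i$. The other double transpositions in $M_i$ form one class of $M_i$. Since $\F=\F_S(A_n)$, the other root involutions in $N_G(V_i)$ also form one class. The element $(1\,2)(5\,6)$ centralizes $V_2^\circ$, so its image under $\varphi_2$, and hence under $\varphi_1$, is a root involution. This proves the claim for $i=1$, and the case $i=2$ is symmetric.

\step{3}{$\varphi_1$ extends to a homomorphism $A_N\to G$.}
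We use Moore's presentation \cite[Kapitel I, \S19]{Hu} of $A_N$ on the generators $x=(1\,2\,3)$ and $t_i=(1\,2)(i\ \,i{+}1)$, $3\le i\le N-1$. The relations are the Coxeter relations of $S_{N-2}$ for the $t_i$, together with $x^3=(xt_3)^3=1$ and $(xt_i)^2=1$ for $i\ge4$. All generators except $t_4$ lie in $M_1$, and all except $t_{N-4}$ lie in $M_2$. We denote their images in $G$ by the same letters. By (1), the only relation left to check is $[t_4,t_{N-4}]=1$.

Let $w:=t_{N-1}$ and $j\in\{3,4,5,N-4,N-3\}$. The elements $t_j$ and $w$ commute and lie together in $N_G(V_1)$ or in $N_G(V_2)$. By (2), $w$, $t_j$ and $t_jw$ are root involutions. A root four-group normalizing $V_i$ centralizes $V_i$, while $w$ centralizes neither $V_1$ nor $V_2$. So $\langle t_j,w\rangle$ is not a root four-group.

By (2), we can identify $C_G(w)$ with $C_{A_N}((1\,2)(3\,4))$ so that root involutions become double transpositions. Then $t_j=\sigma_j\pi_j$, where $\sigma_j\in\{(1\,2),(3\,4)\}$ and $\pi_j$ is a transposition of $\{5,\dots,N\}$. As $t_3,t_4,t_5$ are Coxeter generators of $S_4$, the support of $\pi_4$ lies in the union of the supports of $\pi_3$ and $\pi_5$. The transposition $\pi_{N-4}$ commutes with $\pi_3$ and $\pi_5$. It differs from both, because they commute with $\pi_{N-3}$ and it does not. So $\pi_{N-4}$ and $\pi_4$ are disjoint, and $[t_4,t_{N-4}]=1$.

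\step{4}{Conclusion.}
The image $M\cong A_N$ of this homomorphism contains $N_G(V_1)$ and has odd index in $G$. A Sylow $2$-subgroup of $M$ contains $k$ conjugates of $V_1$ under $M$, so these are all its root four-groups. By Lemmas \ref{altunique} and \ref{altcore}, applied to a conjugate of $M$, we have $M=G$.
\end{proof}

\section{The remaining groups}\label{spor}
The groups $H$ not yet treated satisfy $Y=H$ and lie in one of the sets
\begin{align*}
\mathcal S_1&:=\{A_8,A_9,A_{10},A_{11},M_{12},M_{22},M_{23},J_2,J_3,McL,Ly,\\
&\qquad HS,O'N,Co_3,M_{24},He,PSL_5(2),Suz\},\\
\mathcal S_2&:=\{{}^2F_4(2)',Ru,HN,Th,Co_2,Co_1,J_4,Fi_{22},Fi_{23},Fi_{24}',\mathbb B,\mathbb M\}.
\end{align*}
Here $\mathbb B$ and $\mathbb M$ are the Baby Monster and the Monster. The following is a weak form of the characterizations of the groups in $\mathcal S_1$ by their Sylow $2$-subgroups. We refer to \cite{GH} for the first eleven groups, to \cite{GHs} for $HS$, to \cite{ON,An} for $O'N$, to \cite{So74} for $Co_3$, to \cite{Sch} for $M_{24}$, $He$ and $PSL_5(2)$, and to \cite{Re} for $Suz$.

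\begin{theorem}\label{S1}
A simple group with the $2$-fusion system of a member of $\mathcal S_1$ belongs to $\mathcal S_1$ or is of Lie type in odd characteristic.
\end{theorem}

\begin{proposition}
If $H\in\mathcal S_1$, then $G\approx H$.
\end{proposition}

\begin{proof}
If $G$ is of Lie type in odd characteristic, we apply Section \ref{odd} with $G$ and $H$ interchanged. So let $G\in\mathcal S_1$. For each class of involutions, we record the order of the model of the centralizer fusion system, or $\infty$ if that system is not constrained.
\[
\begin{array}{c|l}
|S|&\\\hline
2^6&A_8,A_9\ (192,96);\quad M_{12}\ (192,48)\\
2^7&A_{10},A_{11}\ (384,\infty);\quad M_{22}\ (384);\quad M_{23}\ (2688);\quad McL\ (\infty);\\
&J_2\ (1920,48);\quad J_3\ (1920)\\
2^9&HS\ (7680,\infty);\quad O'N\ (\infty)\\
2^{10}&Co_3\ (\infty,\infty);\quad M_{24}\ (21504,7680);\quad He\ (21504,\infty);\quad PSL_5(2)\ (21504,1536)
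\end{array}
\]
The two remaining groups $Ly$ and $Suz$ have $|S|=2^8$ and $|S|=2^{13}$. Hence $G\approx H$.
\end{proof}

The groups in $\mathcal S_2$ are characterized by the centralizers of one or two of their involutions. See \cite{P72} for ${}^2F_4(2)'$, \cite{P76} for $Ru$, \cite{Se92} for $HN$, \cite{P77} for $Th$, \cite{Sm} for $Co_2$, \cite{ASp} for $Co_1$, \cite{ASeg} for $J_4$, \cite{A3T} for the Fischer groups, \cite{Se91} for $\mathbb B$ and \cite{GMS} for $\mathbb M$. We only need the following weak form of these results.

\begin{theorem}\label{S2}
Let $H\in\mathcal S_2$, and let $G$ be a simple group with $\F_S(G)=\F_S(H)$ on a common Sylow $2$-subgroup $S$. Then $G\cong H$, provided that each involution $x\in S$ satisfies the following.
\begin{enumerate}
\item[(i)] If $F^*(C_H(x))$ is a $2$-group, then $C_G(x)\cong C_H(x)$.
\item[(ii)] If $F^*(C_H(x))$ is not a $2$-group and $H\ne Ru$, then $C_G(x)$ is the product of a Sylow $2$-subgroup and a normal subgroup isomorphic to $E(C_H(x))$.
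\end{enumerate}
\end{theorem}

\begin{proposition}
If $H\in\mathcal S_2$, then $G\cong H$.
\end{proposition}

\begin{proof}
We use the description of the centralizers in \cite[Table 5.3]{GLS3} and \cite{Atlas}.

\step{1}{If $P:=F^*(C_H(x))$ is a $2$-group, then $x$ is good.}
We have $\Gamma(x)=1$ except in the following cases.
\begin{itemize}
\item $H$ is $J_4$ or $Fi_{24}'$, and $P$ is extraspecial. Then Lemma \ref{good} (iii) applies.
\item $H=Fi_{22}$, $|C_H(x)|=2^{16}3^3$ and $|P|\ge2^{13}$. Elements $\lambda$ of order $3$ satisfy $|C_H(\lambda)|_2\le2^8$, so Lemma \ref{good} (ii) applies.
\item $H=Fi_{23}$, $|P|=2^{11}$ and $C_H(x)/P\cong(3\times PSU_4(2)).2$. If $\lambda$ has order $3$ and maps into $\Gamma(x)$, then its centralizer covers $PSU_4(2)$. As $|C_H(\lambda)|_2\le2^{10}$, we get $|C_P(\lambda)|\le2^4$. So Lemma \ref{good} (ii) applies.
\item $H={}^2F_4(2)'$. For one class, $|\Gamma(x)|=5$, which is divisible by no $2^m-1$ with $m\ge2$. For the other class, $|\Gamma(x)|=3$, $|P|=2^8$ and $|C_H(\lambda)|_2=4$.
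\end{itemize}

\step{2}{All involution centralizers of $G$ are core-free.}
Suppose that $F^*(C_H(x))$ is not a $2$-group. If $H=Ru$, then $C_H(x)\cong2^2\times Sz(8)$. By Lemmas \ref{comp} and \ref{O2}, any component of $\Cb(x)$ is then a Goldschmidt group with $|\Lambda|=7$, and so it is locally balanced.

If $H\ne Ru$, then $C_H(x)$ has a unique component $J$, the group $C_H(x)/J$ is a $2$-group, and $J/Z(J)$ is one of
\[
HS,\quad PSU_6(2),\quad Fi_{22},\quad G_2(4),\quad F_4(2),\quad {}^2E_6(2),\quad \mathbb B.
\]
By Lemma \ref{comp} (iii) and induction, $\Cb(x)$ has a component $L$ with $\F(L)=\F(J)$, $Z(L)=Z(J)$ and $L/Z(L)\cong J/Z(J)$. For the groups listed, this implies $L\cong J$. The group $U:=S\cap J$ is the hyperfocal subgroup of $C_\F(x)$. So $\Cb(x)/L$ is $2$-nilpotent, and $L$ is the only component. It is locally balanced by \cite[Theorem 7.7.1]{GLS3}. As $S$ has a normal elementary abelian subgroup of order $8$, Lemma \ref{balance} gives (2).

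\step{3}{Conclusion.}
Condition (i) of Theorem \ref{S2} follows from (1), (2) and Theorem \ref{fus} (iv). For condition (ii), let $C:=C_G(x)$ and $R:=C_S(x)$. Since $C_H(x)=JR$, we have $\Aut_C(U)=\Aut_L(U)\Aut_R(U)$. So $C=LRC_C(U)$ by the Frattini argument. The group $C_C(L)$ is $2$-nilpotent and core-free, hence a $2$-group. For the groups listed, $C_{\Aut(L)}(U)$ is also a $2$-group. Thus $C_C(U)$ is a $2$-group. It is normalized by $R$ and so lies in $R$. Hence $C=LR$, and Theorem \ref{S2} applies.
\end{proof}

This completes the proof of Theorem \ref{ident}.

\section{Proofs of the main results}\label{main}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that some simple group is not known although its $2$-fusion system has a known component. By Proposition \ref{reduction}, such a group of least order satisfies Hypothesis \ref{hyp}. This contradicts Theorem \ref{ident}. So there is no such group.

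Now let $G$ and $\mathcal C$ be as in the theorem. By Lemma \ref{comp} (i), $\mathcal C$ is a component of $\F(L)$ for some component $L$ of $G/O(G)$. Its image in $\F(L/Z(L))$ is a known component. So $L$ is known, and $\F(L)=\mathcal C$ by Lemma \ref{comp} (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
One implication is Lemma \ref{if}. Suppose that $\F(G)\cong\F(H)$. If $H$ is not a Goldschmidt group, then $\F(H)$ is simple, and $G$ is known by Theorem \ref{B}. So $G$ satisfies (\ref{CK}), and Theorem \ref{ident} gives $G\approx H$.

If $H$ is a Goldschmidt group, then so is $G$, by Theorems \ref{fus} (i) and \ref{groups} (i). Let $S\in\Syl_2(H)$. The triple $(|S|,|Z(S)|,|\Out_H(S)|)$ is $(4,4,3)$ for $PSL_2(q)$ with $q\equiv\pm3\bmod8$, and it is $(8,8,21)$ for ${}^2G_2(q)$ and $J_1$. It is $(2^m,2^m,2^m-1)$ for $PSL_2(2^m)$. For $Sz(2^m)$ and $PSU_3(2^m)$, we have $|Z(S)|=2^m$, and $|S|$ is $2^{2m}$ and $2^{3m}$, respectively. As $PSL_2(4)\cong PSL_2(5)$, it follows that $G\approx H$.
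\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $G$ be a simple group. It has even order by the odd order theorem. If $O_2(\F(G))\ne1$, then $G$ is known by Theorem \ref{groups} (i). Otherwise $\F(G)$ has a component. This component is known by assumption, and so $G$ is known by Theorem \ref{B}.
\end{proof}

\end{document}
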